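# Nodal solutions of the Yamabe equation on closed manifolds without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe equation has a sign-changing solution on every closed manifold of positive Yamabe type. It has infinitely many, with unbounded energy, for every such metric in dimensions 3 to 11, for every locally conformally flat one, and for every one whose Weyl tensor has no zeros. No symmetry or nondegeneracy is assumed.

## 1. Introduction

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$. We assume it has *positive Yamabe type*: the operator $L=-\Delta_g+\frac{n-2}{4(n-1)}R_g$ is positive. We seek sign-changing, or *nodal*, solutions of
$$Lu=|u|^{4/(n-2)}u.\tag{Y}$$

**Previous results.** Infinitely many nodal solutions are known in the presence of special structure. Examples are the round sphere [D, dPMPP, FP], complex and quaternionic projective spaces [FPP], manifolds with suitable isometric group actions [CF], and some specially constructed metrics [PV1].

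For general metrics, the main result is due to Ammann and Humbert [AH, Corollary 1.7]: *if $n\ge11$ and $g$ is not locally conformally flat, then (Y) has a nodal solution.* Clapp, Pistoia and Tavares [CPT] extended this to some manifolds of dimension 10. Premoselli and Vétois [PV2] showed that the minimization problem of [AH] has no solution near the round sphere when $3\le n\le10$. To my knowledge, existence has remained open for general metrics of dimension at most 10 and for general locally conformally flat metrics. The multiplicity question, stated as open in [FP], has remained open in every dimension.

Write $W$ for the Weyl tensor and $S$ for the Euclidean Sobolev constant.

**Theorem 1.** *Let $(M,g)$ have positive Yamabe type, and assume one of the following:*

*(a) $3\le n\le11$;*

*(b) $g$ is locally conformally flat;*

*(c) $W$ vanishes nowhere.*

*Then for every sufficiently large integer $k$, equation (Y) has a nodal solution $u_k$ with*
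$$\int_M|u_k|^{2n/(n-2)}=kS^{n/2}+O(1).$$

**Corollary 2.** *Equation (Y) has a nodal solution on every closed manifold of positive Yamabe type. In every dimension, it has infinitely many for an open dense set of metrics of positive Yamabe type.*

*Proof.* The manifolds not covered by (a) or (b) are covered by [AH]. For $n\ge12$, the bundle of Weyl tensors has rank greater than $n$, so (c) is open and dense by jet transversality. ∎

We do not prove infinite multiplicity when $n\ge12$ and $W$ vanishes somewhere but not identically.

**Method.** The *crown* of del Pino, Musso, Pacard and Pistoia [dPMPP] is a solution on $S^n$ made of one bubble and a ring of $k$ bubbles of the opposite sign. We use it in two ways.

1. Seen from one ring bubble, all the others lie in a ball of radius $O(1/k)$. We replace that bubble by a positive solution on $M$.
2. When $n\ge10$ and $W$ has no zeros, we put the whole crown in a small ball and maximize the energy over its conformal placements.

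Both constructions need a quantitative version of the nondegeneracy of the crown, which we prove in all dimensions.

The Fourier decomposition in §4, and the inequality it leads to, come from Musso and Wei [MW]; see also [LS]. Crowns were used as building blocks in [SWY]. The Weyl term in §6.3 appears in [PV1, PR], and the use of analyticity near degenerate minimizers follows [RV].

**Conventions.** Put
$$s=n-2,\qquad p=\frac{n+2}{s},\qquad \varepsilon=\frac1k,\qquad \ell=\log k,$$
$$f(u)=|u|^{p-1}u,\qquad G(u)=\frac{|u|^{p+1}}{p+1},\qquad \|u\|^2=\int uLu,\qquad I(u)=\tfrac12\|u\|^2-\int G(u).$$
We use the same notation on $\dot H^1(\mathbb R^n)$. Critical points of $I$ are $C^3$ solutions. Throughout, $k$ is large, and constants are independent of $k$ unless stated otherwise.

## 2. Approximate solutions

### 2.1 Flat bubbles and crowns

For $z=(x,\mu)\in\mathbb H=\mathbb R^n\times(0,\infty)$, let
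$$U_z(\xi)=(ns)^{s/4}\Big(\frac{\mu}{\mu^2+|\xi-x|^2}\Big)^{s/2},\qquad U=U_{(0,1)}.$$
Then $-\Delta U_z=U_z^p$ and $I(U_z)=I_*:=S^{n/2}/n$. The kernel of the linearized operator in $\dot H^1$ is spanned by the derivatives $\partial_zU_z$ [BE].

Möbius transformations permute the bubbles and act on $\mathbb H$ by hyperbolic isometries. Thus $\Gamma=\int U_z^pU_{z'}$ depends only on the invariant $\chi=\mu\mu'/|z-z'|^2$. For some $\gamma>0$ and every $d\ge0$,
$$(\chi\partial_\chi)^d(\Gamma-\gamma\chi^{s/2})=O(\chi^{s/2+1})\qquad(\chi\to0).\tag{1}$$
This follows by taking $z=(0,t)$ and $z'=(0,1)$, for which $\Gamma=t^{s/2}\int U(\xi)^pU(t\xi)\,d\xi$.

Set
$$\theta_j=2\pi j/k,\qquad K(\theta)=|\sin(\theta/2)|^{-s},\qquad \mathsf A_0=\sum_{l=1}^{k-1}K(\theta_l).$$
Let $q=(1+o(1))/\mathsf A_0$; its exact value is fixed in §4. Then $q\asymp\varepsilon^s$ for $n\ge4$ and $q\asymp\varepsilon/\ell$ for $n=3$. Put $\tau=q^{2/s}\lesssim\varepsilon^2$.

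For a cyclic sequence $y=(a_j,b_j,h_j)_{j=1}^k$ in $\mathbb R\times\mathbb R\times\mathbb R^{n-1}$, define
$$[y]_j^2=a_j^2+b_j^2+|h_j|^2+k^2(b_{j+1}-b_j)^2+k^2|h_{j+1}-h_j|^2,$$
$$\|y\|_\infty=\max_j[y]_j,\qquad |y|^2=\sum_j[y]_j^2.$$
Our configurations always have $\|y\|_\infty\le r_0$, a small fixed number. Put
$$q_j=q(1+a_j),\qquad \omega_j=\big(\sqrt{1-|h_j|^2}\,e^{i(\theta_j+b_j)},h_j\big)\in S^n.$$
In the ball model of hyperbolic space, take the points
$$\zeta_0=0,\qquad \zeta_j=(1-4q_j^{2/s})^{1/2}\omega_j\quad(1\le j\le k).$$
In this model $\chi=(1-|\zeta|^2)(1-|\zeta'|^2)/(4|\zeta-\zeta'|^2)$. Hence, for distinct $i,j\ge1$,
$$\chi_{0j}^{s/2}=q_j(1+O(\varepsilon^2)),\qquad 
\chi_{ij}^{s/2}=\frac{2^sq_iq_j}{|\omega_i-\omega_j|^s}(1+O(\varepsilon^2)).\tag{2}$$
Since $|\omega_i-\omega_j|\asymp\varepsilon\operatorname{dist}(i-j,k\mathbb Z)$, we obtain
$$\chi_{ij}\lesssim\tau\quad(i\neq j),\qquad \sum_{i:\,i\ne j}\chi_{ij}^{s/2}\lesssim q\quad(j\ge1).\tag{3}$$

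Let $Y$ be the subspace defined by $\sum b_j=0$ and $\sum h_je^{i\theta_j}=0$. Infinitesimal rotations of the configuration are transverse to $Y$ at $y=0$, and remain so for $\|y\|_\infty\le r_0$.

### 2.2 Placements

We project the crown to $\mathbb R^n$ from a pole that moves with the ring.

Take a partition of unity $\psi_j$ on the equator, supported in $[\theta_{j-1},\theta_{j+1}]$, with $|\psi_j'|\lesssim k$. Extend it to $S^n$ using a fixed cutoff. Let $\Theta_y(\omega)$ be the radial projection to $S^n$ of
$$\omega+\sum_j\psi_j(\omega)\big(\omega_j(y)-\omega_j(0)\big).$$
This diffeomorphism sends $\omega_j(0)$ to $\omega_j(y)$. Its $y$-derivatives in directions with $\|\dot y\|_\infty\le1$ are bounded in $C^1(S^n)$.

Fix $\mathbf n\in S^n$ and a Möbius map $\mathcal C$ from the ball to $\mathbb H$ with $\mathcal C(0)=(0,1)$ and $\mathcal C(\mathbf n)=\infty$. For $R\in O(n+1)$, put $\omega=R^{-1}\mathbf n$. Let $R_y$ be the shortest rotation taking $\Theta_y\omega$ to $\omega$, followed by $R$. For $\delta>0$, define
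$$z_j=(x_j,\mu_j)=\delta\,\mathcal C(R_y\zeta_j),\qquad U_j=U_{z_j}.$$
In particular $z_0=(0,\delta)$.

The map $R\mapsto R_y$ is a diffeomorphism, since it is $O(n)$-equivariant and covers $\Theta_y$. Therefore
$$(R,y)\longmapsto(R_y\zeta_j)_{j=1}^k\quad\text{is a submersion, with }y\text{ restricted to }Y.\tag{4}$$

### 2.3 Building blocks on $M$

By [LP, §5], there are conformal metrics $g_x=\Lambda_x^{4/s}g$, smooth in $x\in M$, with $\Lambda_x(x)=1$ and $d\Lambda_x(x)=0$, such that in $g_x$-normal coordinates at $x$,
$$\det g_x=1+O(r^{n+5}),\qquad R_{g_x}=O(r^2),\qquad \Delta R_{g_x}(x)=-\tfrac16|W(x)|^2.$$
In case (b), choose $g_x$ flat near $x$. Let $\varrho_x^2$ be smooth on $M\times M$, positive off the diagonal, and equal to $\operatorname{dist}_{g_x}(x,\cdot)^2$ near it. For $z=(x,\mu)$, set
$$v_z=(ns)^{s/4}\Lambda_x\Big(\frac{\mu}{\mu^2+\varrho_x^2}\Big)^{s/2},\qquad E_z=Lv_z-v_z^p.$$
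Computing in $g_x$-normal coordinates gives the standard estimates
$$E_z=O\big((\mu+\varrho_x)^2v_z\big),\qquad E_z=O(\mu^{s/2})\ \text{ in case (b)},\tag{5}$$
$$I(v_z)-I_*=\begin{cases}O(\mu^s|\log\mu|)&n\le6\text{ or case (b)},\\-\gamma'|W(x)|^2\mu^4+O(\mu^5|\log\mu|)&n\ge7,\end{cases}\tag{6}$$
where $\gamma'>0$. The same computation allows any number of derivatives $\partial_x$ and $\mu\partial_\mu$ in (6).

In a $g$-normal chart of fixed radius, $g_x$ is Euclidean up to $O(|x|^2+|\xi|^2)$. By Taylor's formula,
$$\frac{v_z}{U_z}=\Lambda_x(\xi)\Big(1+\frac{Q(x,\xi)[\xi-x,\xi-x]}{\mu^2+|\xi-x|^2}\Big)^{-s/2},$$
where $\Lambda_x-1$ and $Q$ are smooth and $O(|x|^2+|\xi|^2)$. Thus
$$v_z-U_z\ \text{ and }\ \mu\partial_z(v_z-U_z)\ \text{ are }\ O\big((|z|^2+|\xi|^2)U_z\big).\tag{7}$$

The next lemma handles possible degeneracy of the Yamabe minimizers.

**Lemma 3.** *Suppose $M$ is not conformal to the round sphere. There are a finite-dimensional space $X\subset C^\infty(M)$ with $L^2$-projection $\Pi$, an open subset $O$ of its unit sphere, and smooth positive functions $v^\kappa$, analytic in $\kappa$ near $\overline O$, such that:*

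1. *$\Pi v^\kappa\in(0,\infty)\kappa$, and $E^\kappa:=Lv^\kappa-(v^\kappa)^p\in X\cap\kappa^\perp$;*
2. *$I''(v^\kappa)$ is nondegenerate on $\mathbb R\kappa\oplus X^\perp$;*
3. *$\Phi(\kappa):=I(v^\kappa)$ attains its minimum $\Phi_0$ over $\overline O$ only in $O$, and $\|E^\kappa\|\lesssim(\Phi-\Phi_0)^{1/2}$.*

*Proof.* By the strict inequality of Aubin and Schoen [LP], the set $\mathcal K$ of positive least-energy solutions is nonempty and compact in $C^\infty$. Let $X$ be spanned by sufficiently many of the first eigenfunctions of $L$, so that $I''(u)>0$ on $X^\perp$ for every $u\in\mathcal K$. Put $\kappa(u)=\Pi u/\|\Pi u\|_2$. Since $I''(u)[u,u]<0$, the Hessian is nondegenerate on $\mathbb Ru\oplus X^\perp=\mathbb R\kappa(u)\oplus X^\perp$.

For large $X$, the map $\kappa$ is injective on $\mathcal K$. Indeed, suppose $\psi=u-tu'\in X^\perp$. Pairing with the first eigenfunction gives $t\asymp1$. Equality of the $L^{p+1}$ norms of $u$ and $u'$ gives $|t-1|\lesssim\|\psi\|_2$. The equations then give $\|L\psi\|_2\le C\|\psi\|_2$, with $C$ independent of $X$. Hence $\psi=0$ and $t=1$.

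The analytic implicit function theorem in $C^{2,1/2}$ gives critical points $v^\kappa$ of $I$ on $\mathbb R\kappa\oplus X^\perp$ for $\kappa$ near $\kappa(\mathcal K)$. The local branches agree by compactness and injectivity. Since $I'(v^\kappa)v^\kappa=0$, the value $\Phi(\kappa)$ is at least the least energy, with equality exactly on $\kappa(\mathcal K)$. Finally, $\|E^\kappa\|\asymp|\nabla\Phi|\lesssim(\Phi-\Phi_0)^{1/2}$. ∎

### 2.4 Three settings

Let $\mathcal P$ be the orthonormal frame bundle. A frame $e\in\mathcal P$ gives a normal chart, in which we regard the $x_j$ as points of $M$. Fix $0<\beta\le1/10$; it may be decreased in §6.2. We define functions $v_0,\dots,v_k$ in three settings.

**Flat setting.** Take $v_j=U_j$ on $\mathbb R^n$.

**Setting I** ($n\le11$ or case (b), with $M$ not conformal to the sphere). Fix $R$ with $R\omega_k(0)=\mathbf n$, so that $x_k=0$. The parameter set $\mathcal B$ consists of the pairs $(e,\kappa)$ satisfying
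$$\Phi(\kappa)-\Phi_0\le\varepsilon^s,\qquad \varepsilon^8|W(x_0)|^2\le\varepsilon^{s+2\beta}.$$
The second condition is automatic if $n\le9$ or (b) holds. Determine $\delta$ by $U_k(0)=v^\kappa(x_0)$. Take $v_k=v^\kappa$, and $v_j=v_{z_j}$ for $j<k$.

**Setting II** ($n\ge10$ and $W$ nowhere zero). The set $\mathcal B$ consists of the triples $(e,R,\delta)$ with $\sum_j\mu_j^4\le\varepsilon^{s+2\beta}$ at $y=0$. Take $v_j=v_{z_j}$ for all $j$.

On $M$, call an index *small* if $v_j=v_{z_j}$. For small indices,
$$\mu_j\lesssim\varepsilon^2,\qquad |z_j|\lesssim\varepsilon.\tag{8}$$
In Setting II, this follows from $s\ge8$ and $|z_j-z_0|^2=\mu_0\mu_j/\chi_{0j}$. (The values of $\mu_j$ at different $y$ are comparable by (10) below.) In Setting I, we have $\mu_k\asymp1$, $\delta\asymp\tau$ and $|z_j|\lesssim\tau/|\zeta_j-\omega_k|$. Consequently
$$\mu_j\asymp\chi_{jk}\ \ (j<k),\qquad \sum_{j<k}\mu_j^{s/2}\lesssim\varepsilon^s,\qquad \sum_{j<k}\mu_j^a\lesssim\varepsilon^{2a}\ \ (a\ge1).\tag{9}$$

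The parameters $(\mathfrak b,y)\in\mathcal B\times Y$ map submersively to the space of all small $z_j\in M\times(0,\infty)$, together with $\kappa$ in Setting I. In Setting II, this follows directly from (4). In Setting I, restrict (4) to the preimage of $\{R_y\omega_k=\mathbf n\}$. The frame supplies the remaining rotations, and $|\zeta_k|$ controls $\mu_0$.

### 2.5 Differentiating estimates

A *path* means either a line $y+t\dot y$ with $\|\dot y\|_\infty\le1$, or a unit-speed geodesic in $\kappa$. Along a path,
$$|\partial_t^d(z_i-z_j)|\lesssim|z_i-z_j|,\qquad |\partial_t^d\mu_j|\lesssim\mu_j.\tag{10}$$

A $\kappa$-path only dilates the configuration, so (10) is clear for it. For a $y$-path, put $\eta_j=R_y\zeta_j-\mathbf n=R_y(\zeta_j-\Theta_y\omega)$. The $C^1$ bounds on $\Theta_y$ give
$$|\partial_t^d\eta_j|\lesssim|\eta_j|,\qquad |\partial_t^d(\eta_i-\eta_j)|\lesssim|\eta_i-\eta_j|.$$
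Up to a similarity, $\mathcal C$ is the inversion $\eta\mapsto\eta/|\eta|^2$, which preserves these bounds. To see this, use the mean value theorem when $|\eta_i-\eta_j|\le\frac12\max(|\eta_i|,|\eta_j|)$, and estimate the two images separately otherwise. Finally, $\mu_j=\delta(1-|\zeta_j|^2)/|\eta_j|^2$. This proves (10).

Fix a large order $d_0$. By (10), the map $z_j\mapsto\partial_t^dx_j|_{t=0}$ is uniformly Lipschitz. Extend it to a Lipschitz map on $\mathbb R^{n+1}$, and call its restriction to $\mathbb R^n\times\{0\}$ $\Xi_d$. On $M$, cut $\Xi_d$ off near the boundary of the chart. For small $t$,
$$\Psi_t=\mathrm{id}+\sum_{d=1}^{d_0}\frac{t^d}{d!}\Xi_d$$
is bi-Lipschitz. At $t=0$, for every $j$,
$$|\partial_t^d(\Psi_t(\xi)-x_j(t))|\lesssim\mu_j+|\xi-x_j|.\tag{11}$$

We write $u=\mathcal O(v)$ if $|\partial_t^d(u_t\circ\Psi_t)|\lesssim v$ at $t=0$ for $0\le d\le d_0$. For numbers, omit $\Psi_t$. By change of variables, $u=\mathcal O(v)$ implies $\int u=\mathcal O(\int v)$.

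The explicit formulas above, together with (10) and (11), give $v_j=\mathcal O(v_j)$. They also show that **(2), (5), (6) and (7) hold with $\mathcal O$ in place of $O$**, with $|z|^2$ replaced by $\varepsilon^2$ in (7).

## 3. Finite-dimensional reduction

Set $\sigma_0=-1$ and $\sigma_j=1$ for $j\ge1$. Put $w=\sum\sigma_jv_j$ and $E_j=Lv_j-v_j^p$. At each point let $A=\max_jv_j$, let $\sum'$ omit one index attaining this maximum, and put $B=\sum'v_j$. Define
$$\lambda^2=\begin{cases}\ell^{-2}&n=3,\\ \varepsilon^2&n=4,\\ \varepsilon^{s+1}\ell&n\ge5.\end{cases}$$

**Lemma 4.** *We have*
$$\int\Big(A^{p-1}B^2+B^{p+1}+A\sum{}'v_j^p\Big)\lesssim\lambda^2.\tag{12}$$
*Moreover, $\|\sum'v_j^{p-1}\|_{n/2}\to0$ and $\sum_{j\ \mathrm{small}}\|E_j\|_{H^{-1}}\lesssim\lambda$.*

*Proof.* In the chart, $v_j\asymp U_j$. Outside it, $v_j$ is comparable to the values of $U_j$ on a fixed annulus. Thus the first two assertions reduce to the flat setting.

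By conformal invariance we use the *spherical picture*, in which $U_0$ is constant and $U_j\asymp q(\tau+r_j)^{-s}$, where $r_j=|\cdot-\omega_j|$. Put $r=\min_jr_j$. Summing along the ring gives, for $r\le\varepsilon$,
$$A\lesssim1+q(\tau+r)^{-s},\qquad B+\sum{}'U_j^p+\sum{}'U_j^{p-1}\lesssim1.$$
For $r\ge\varepsilon$, it gives
$$A\lesssim1,\qquad \sum{}'U_j^p\lesssim(\varepsilon/r)^{n+1},\qquad \sum{}'U_j^{p-1}\lesssim(\varepsilon/r)^3,$$
$$B\lesssim(\varepsilon/r)^{s-1}\quad(n\ge4),\qquad B\lesssim\ell^{-1}\log(4/r)\quad(n=3).$$
The $k$ balls forming $\{r\le\varepsilon\}$ contribute $O(\varepsilon^{n-1}\ell)$ to (12) if $n\ge4$, and $O(\varepsilon)$ if $n=3$. For $\rho\ge\varepsilon$, the set $\{r\le\rho\}$ has volume $O(\rho^{n-1})$. Integration proves both assertions.

By (5), $\|E_j\|_{2n/(n+2)}\lesssim\mu_j^{\min(4,s/2)}|\log\mu_j|$. In case (b), the bound is $O(\mu_j^{s/2})$. In Setting I, sum using (9). In Setting II, the sum is $O(k\max\mu_j^3)=O(\varepsilon^{3s/4-1})$. Both sums are $O(\lambda)$. ∎

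For a bubble, let $Z_j$ be the vector $v_j^{p-1}\mu_j\partial_{z_j}v_j$. For $v_k=v^\kappa$, let $Z_k$ be an $L^2$-orthonormal basis of $X\cap\kappa^\perp$, chosen locally smoothly in $\kappa$. In both cases $Z_j=\mathcal O(v_j^p)$.

Define $T_j:H^1\to L^2$ by $T_j\phi=\sqrt p\,v_j^{2/s}\phi$. Let $P_j$ be the orthogonal projection onto the span of the components of $v_j^{-2/s}Z_j$. Their Gram matrices are uniformly bounded and invertible. Put $T=(T_j)_j$ and $P=\bigoplus P_j$.

**Lemma 5.** *The operator $T$ is uniformly bounded, and $1-P-TT^*$ is uniformly invertible on $\bigoplus_jL^2$.*

*Proof.* The block $T_iT_j^*$ equals $p\,v_i^{2/s}L^{-1}v_j^{2/s}$.

For a flat bubble, $T_jT_j^*$ is compact and self-adjoint, and $P_j$ projects onto its eigenspace for the eigenvalue 1. Hence $1-P_j-T_jT_j^*$ is invertible. For a small bubble on $M$, the rescaled block converges in norm to the flat one. Indeed, the Green function is asymptotically Euclidean on $B(x_j,C\mu_j)$, and outside this ball $v_j^{2/s}$ has small $L^n$ norm when $C$ is large. For $v^\kappa$, invertibility is equivalent to Lemma 3(2).

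For an off-diagonal flat block, conformal invariance reduces us to concentric bubbles of scales 1 and $t\asymp\chi_{ij}$. Put $\rho_t=t/(t^2+|\xi|^2)$. If $n\ge4$, the Hardy–Littlewood–Sobolev inequality bounds the norm by
$$C\|\rho_1\|_{4n}\|\rho_t\|_{4n/7}\lesssim t^{3/4}.$$
If $n=3$, the Hilbert–Schmidt norm is $O(\|\rho_t\|_2)=O(t^{1/2})$.

On $M$, the Green function is $O(\operatorname{dist}^{-s})$. The same bounds therefore hold, with an additional $O(\varepsilon^2)$ from outside the chart. For a block involving $v^\kappa$, replace $\rho_1$ by a constant on $M$.

By (3), the off-diagonal row sums are $O(\varepsilon^{1/2})$ for $n\ge4$ and $O(1/\ell)$ for $n=3$. Schur's test completes the proof. ∎

Define
$$N(\phi)=G(w+\phi)-\sum_jG(v_j)-\sum_j\sigma_jv_j^p(w-\sigma_jv_j+\phi),$$
$$\mathcal L(\phi,c)=\tfrac12\|\phi\|^2+\sum_{j\ \mathrm{small}}\sigma_j\int E_j\phi-\int N(\phi)-\sum_jc_j\cdot\int Z_j\phi.$$
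The multipliers $c$ carry the Euclidean norm. If $\int Z_j\phi=0$ for all $j$, direct expansion gives
$$I(w+\phi)=\sum_jI(v_j)-\sum_{i<j}\sigma_i\sigma_j\Gamma_{ij}+\mathcal L(\phi,c),\qquad 
\Gamma_{ij}=\int v_i^pv_j-\int E_jv_i.\tag{13}$$

**Proposition 6.** *In a ball of fixed radius about the origin, $\mathcal L$ has a unique critical point $(\phi,c)$. Write $\mathcal J=\mathcal L(\phi,c)$ and $F=I(w+\phi)$. Then:*

1. *$\|\phi\|+|c|\lesssim\lambda$. Every point $\mathbf p$ of the ball is within $O(\|D\mathcal L(\mathbf p)\|)$ of $(\phi,c)$, and $|\mathcal J-\mathcal L(\mathbf p)|\lesssim\|D\mathcal L(\mathbf p)\|^2$.*
2. *$F$ is $C^2$. Along paths, $|\partial_t^d\mathcal J|\lesssim\lambda^2$ for $0\le d\le2$. If $n\le4$, then $F$ is smooth and this bound holds for every $d$.*
3. *If $F$ is critical with respect to all the parameters of the blocks $v_j$, then $w+\phi$ is a nodal solution.*

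*Proof.* Put $\bar B=B+|\phi|$. With $\phi\circ\Psi_t$ held fixed, we have
$$\begin{aligned}|\partial_t^dN|&\lesssim A^{p-1}\bar B^2+\bar B^{p+1}+A\sum{}'v_j^p&&(0\le d\le2),\\
|\partial_t^dN'|&\lesssim A^{p-1}\bar B+\bar B^p&&(0\le d\le1).\end{aligned}\tag{14}$$
To check this, write $w+\phi=u+u'$, where $u=\pm A$ is the dominant block. The terms of $N$ other than $G(u+u')-G(u)-f(u)u'$ satisfy (14) directly. If $\bar B\le A/2$, this last expression is $|u|^{p-1}u'^2$ times a smooth function of $u'/u$. Otherwise, differentiate its three terms separately. In both cases use $u=\mathcal O(A)$ and $u'=\mathcal O(\bar B)$.

Lemma 5 gives $\int A^{p-1}\psi^2\lesssim\|\psi\|^2$. Thus Lemma 4 and (14) imply $\|D\mathcal L(0)\|\lesssim\lambda$. For any $\eta>0$,
$$\Big|f'(w+\phi)-p\sum v_j^{p-1}\Big|\le\eta A^{p-1}+C_\eta\bar B^{p-1}+p\sum{}'v_j^{p-1}.$$
Identify the multipliers with the range of $P$. On a small fixed ball, $D^2\mathcal L$ is then as close as we wish to
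$$(\psi,c)\longmapsto\big(\psi-T^*(T\psi+c),\,-PT\psi\big).$$
This operator is uniformly invertible. The preimage of $(\psi_1,-c_1)$ is $(\psi_1+T^*\mathbf g,\,P\mathbf g-c_1)$, where $(1-P-TT^*)\mathbf g=T\psi_1-c_1$. The contraction principle gives existence, uniqueness and assertion 1.

For assertion 2, pull $\mathcal L$ back by $\Psi_t$. At the critical point, (14) and Lemmas 4 and 5 give $|\partial_t^d\mathcal L|\lesssim\lambda^2$ and $\|\partial_tD\mathcal L\|\lesssim\lambda$. Now use
$$\mathcal J'=\partial_t\mathcal L,\qquad 
\mathcal J''=\partial_t^2\mathcal L-\big\langle(D^2\mathcal L)^{-1}\partial_tD\mathcal L,\partial_tD\mathcal L\big\rangle.$$
If $n\le4$, then $G$ is a polynomial, and (14) holds for every $d$. Hölder's inequality also gives $\|\partial_t^dD^j\mathcal L\|\lesssim1$ for $j\ge2$. By induction, all $t$-derivatives of the pulled-back critical point are $O(\lambda)$, and those of $\mathcal J$ are $O(\lambda^2)$.

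For assertion 3, write $I'(w+\phi)=\sum\hat c_i\cdot Z_i$. Here $\hat c=c$, except that $\hat c_k$ absorbs $E^\kappa$ in Setting I. If $\partial$ is $\mu_j\partial_{z_j}$, or $\partial_\kappa$ for the block $v^\kappa$, differentiating the constraints gives
$$\partial F=\sigma_j\sum_i\hat c_i\cdot\int Z_i\,\partial v_j-\hat c_j\cdot\int\phi\,\partial Z_j.\tag{15}$$
The diagonal blocks $\int Z_j\partial v_j$ are uniformly invertible. By (3), the off-diagonal blocks have row and column sums $O(kq)=o(1)$. The last term is $O(\lambda|\hat c_j|)$. Hence $dF=0$ forces $\hat c=0$.

Finally, $\int v_j^p(w+\phi)=\sigma_jS^{n/2}+o(1)$ for $j=0,1$, so the solution changes sign. ∎

We write $F_0,\mathcal J_0$ in the flat setting and $F_M,\mathcal J_M$ on $M$. By Möbius invariance, $F_0$ and $\mathcal J_0$ depend only on $y$.

## 4. Quantitative nondegeneracy of the crown

Put $\bar q=q^2k^s$. Thus $\bar q\asymp\varepsilon^s$ for $n\ge4$ and $\bar q\asymp\varepsilon\ell^{-2}$ for $n=3$. Hessians are measured using the Euclidean norm $|\cdot|$ of §2.1.

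**Proposition 7.** *One can choose $q$ so that $dF_0(0)=0$. All eigenvalues of $D^2F_0(0)|_Y$ then have modulus $\gtrsim\bar q$. Moreover,*
$$\|D^2F_0(y)-D^2F_0(0)\|=o(\bar q)\qquad\text{for }|y|\le\varepsilon^\beta.$$

*Proof.* By (1)–(3) and (13),
$$F_0=(k+1)I_*+\gamma\mathcal E+\mathcal J_0+\mathcal O(\varepsilon q),\qquad 
\mathcal E=\sum_{j\ge1}q_j-\sum_{1\le i<j}\frac{2^sq_iq_j}{|\omega_i-\omega_j|^s}.\tag{16}$$

**Step 1: the critical point.** Start with $q=1/\mathsf A_0$. On the line $a_j\equiv a$, $b=h=0$,
$$F_0=(k+1)I_*+\tfrac12\gamma kq\,(1-a^2+o(1)).$$
There is a maximum at some $a=o(1)$; absorb it into $q$. The function $F_0$ is invariant under cyclic shifts, addition of a constant to $b$, and $h\mapsto-h$. Therefore $dF_0(0)=0$.

**Step 2: the Hessian of $\mathcal E$.** These symmetries split the Hessian into Fourier modes $0\le m\le k/2$, and separate $h$ from $(a,b)$. For $0<m<k/2$, write
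$$a_j=\operatorname{Re}(\alpha e^{im\theta_j}),\qquad b_j=m^{-1}\operatorname{Im}(\alpha'e^{im\theta_j}).$$
Then $|y|^2\asymp k(|\alpha|^2+|\alpha'|^2)+m^2\sum|h_j|^2$. The quadratic Taylor term of $\mathcal E$ is
$$-\frac{kq^2}{4}\big(\mathsf A_m|\alpha|^2-2\mathsf B_m\operatorname{Re}(\alpha\overline{\alpha'})+\mathsf C_m|\alpha'|^2\big)+\frac{sq^2}{4}(\mathsf G_m-\mathsf G_1)\sum|h_j|^2.$$
Here, summing over $\theta=\theta_1,\dots,\theta_{k-1}$,
$$\mathsf A_m=\sum K\cos m\theta,\qquad \mathsf B_m=-\frac1m\sum K'\sin m\theta,$$
$$\mathsf C_m=\frac1{m^2}\sum K''(1-\cos m\theta),\qquad \mathsf G_m=\sum K\,\frac{\sin^2(m\theta/2)}{\sin^2(\theta/2)}.$$
For $m=k/2$, take $\alpha$ real and $\alpha'$ imaginary; then $\mathsf B_m=0$, and $k/4$ becomes $k/2$. For $m=0$, the form on $Y$ is $-q^2\mathsf A_0\sum(\frac12a_j^2+\frac s4|h_j|^2)$.

For $m\ge1$, we have $\mathsf G_m\asymp m^2k^s$ if $n\ge4$, and $\mathsf G_m\asymp m^2k\log(k/m)$ if $n=3$. The ratio $\mathsf G_m/\mathsf G_1$ tends to $m^2$ for fixed $m$, and to infinity if $m\to\infty$. Hence $\mathsf G_m-\mathsf G_1\gtrsim\mathsf G_m$ for $m\ge2$. The first mode of $h$ is excluded from $Y$.

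We claim that
$$\mathsf M_m=\begin{pmatrix}\mathsf A_m&-\mathsf B_m\\-\mathsf B_m&\mathsf C_m\end{pmatrix}$$
has eigenvalues of opposite signs and of modulus $\gtrsim k^s$.

Suppose $n\ge4$. Put $\vartheta=2\pi m/k$ and $\varphi(\vartheta)=\sum_{l\ge1}(1-\cos l\vartheta)/l^n$. Dominated convergence, with majorant $Cl^{-s}$, gives uniformly in $m$
$$\frac{\mathsf M_m}{2(k/\pi)^s}=\begin{pmatrix}\varphi''&-s\varphi'/\vartheta\\-s\varphi'/\vartheta&s(s+1)\varphi/\vartheta^2\end{pmatrix}+o(1).$$
The limiting determinant is $s\big((s+1)\varphi\varphi''-s\varphi'^2\big)/\vartheta^2$. Its limit at zero is $\frac12s(1-s)\varphi''(0)^2<0$. On $(0,\pi)$,
$$-\varphi'''=\sum_l\frac{\sin l\vartheta}{l^{s-1}}=\frac1{(s-2)!}\int_0^\infty\frac{t^{s-2}e^{-t}\sin\vartheta}{|1-e^{-t+i\vartheta}|^2}\,dt>0.$$
Since $(\varphi'^2-2\varphi\varphi'')'=-2\varphi\varphi'''$, we get $\varphi'^2>2\varphi\varphi''$ on $(0,\pi]$. The determinant is therefore negative on all of $[0,\pi]$, proving the claim.

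Suppose $n=3$. Then $\mathsf C_m\gtrsim k\log(k/m)$. Also,
$$K(\theta)(1-\cos m\theta)=2\sum_{j=1}^m\sin\big((j-\tfrac12)\theta\big)\qquad(0<\theta<2\pi).$$
Differentiate twice and sum over the $\theta_l$ to obtain
$$\mathsf A_m-2\mathsf B_m+\mathsf C_m=-\frac2{m^2}\sum_{j=1}^m(j-\tfrac12)^2\cot\frac{(j-\frac12)\pi}{k}\le-\frac kC.\tag{17}$$
Testing $\mathsf M_m$ on $(0,1)$ and $(1,1)$ proves the claim.

**Step 3: the Hessian of $\mathcal J_0$.** On a single mode, $\|y\|_\infty^2\lesssim\varepsilon|y|^2$. Proposition 6 gives $\|D^2\mathcal J_0(0)\|\lesssim\varepsilon\lambda^2$. For $n\ge4$, this is $o(\bar q)$, and the eigenvalue bound follows.

For $n=3$, it is only $O(\bar q)$. We need the following improvement.

*Let $y$ lie in mode $m$, with $\|y\|_\infty\le1$. Suppose either that $m\to\infty$, or that $m\ge1$ is fixed, $h=0$ and $\alpha=\alpha'$. Then $D^2\mathcal J_0(0)[y,y]=o(\ell^{-2})$.*

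For each fixed small $t$, the measures $k^{-1}\sum(1+ta_j)\delta_{\omega_j(ty)}$ converge to the uniform measure on the equator, and their supports approach the equator. In the second case, this holds because $\theta\mapsto\theta+tb(\theta)$ pushes $(1+tb')\,d\theta$ forward to $d\theta$.

In the spherical picture, $\ell\sum_{j\ge1}U_j$ therefore converges locally uniformly off the equator to a function $\Sigma$ independent of $t$. By the proof of Lemma 4, the region $\{r<\rho\}$ contributes at most $(o(1)+O(\rho))\ell^{-2}$ to (12). Consequently
$$\ell^2N(0)\to\tfrac52U_0^4\Sigma^2\ \text{ in }L^1,\qquad \ell N'(0)\to5U_0^4\Sigma\ \text{ in }H^{-1}.$$
Every weak $H^1$ limit $\psi$ of $\ell\phi$ satisfies
$$L\psi-5U_0^4\psi=5U_0^4\Sigma+\bar c\cdot Z_0,\qquad \int Z_0\psi=0.$$
The equation holds first off the equator, and then everywhere because the equator has zero capacity. These conditions determine $\psi$ uniquely. Testing the equation for $\phi$ against $\phi$ gives
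$$\mathcal J_0=-\int N(0)-\tfrac12\int N'(0)\phi+O(\lambda^3).$$
Thus $\ell^2\mathcal J_0(ty)$ converges to a constant independent of $t$. These functions of $t$ are bounded in $C^3$, so their second derivatives tend to zero. This proves the improvement.

It suffices to verify the eigenvalue bound along sequences with $m\to\infty$ or $m$ fixed. In the first case the error is negligible. In the second, Step 2 gives an extra factor $\ell$ on mode zero, on the $h$ variables, and on $\{\alpha=0\}$. This dominates the $O(\bar q)$ error. On $\{\alpha=\alpha'\}$, use (17) and the improvement. The Hessian has opposite definite signs, of size $\gtrsim\bar q$, on the last two complementary subspaces. The min–max principle gives the bound.

**Step 4: nearby Hessians.** Let $\mathcal T$ be a shift-invariant $d$-linear form of norm at most $C_0$ with respect to $\|\cdot\|_\infty$, where $d\ge2$. Then
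$$|\mathcal T(y_1,\dots,y_d)|\lesssim\varepsilon\,\ell^{d/2}C_0\prod_i|y_i|.\tag{18}$$
Indeed, let $\mathsf S$ be the shift, and let $\eta_1,\dots,\eta_k$ be independent uniform $d$-th roots of unity. Put $\tilde y_i=\sum_r\eta_r\mathsf S^ry_i$. After complexifying $\mathcal T$,
$$\mathbb E\,\mathcal T(\tilde y_1,\dots,\tilde y_d)=k\,\mathcal T(y_1,\dots,y_d).$$
Hoeffding's inequality and a union bound give $\mathbb E\|\tilde y_i\|_\infty^d\lesssim\ell^{d/2}|y_i|^d$. This proves (18).

Apply (18) to the derivatives at zero of $F_0$ if $n\le4$, and of $\gamma\mathcal E$ if $n\ge5$. All derivatives of positive order of these functions are $O(kq)$ with respect to $\|\cdot\|_\infty$. Taylor expansion to a large fixed order $d$ bounds the change in the Hessian by
$$C\big(q\ell^{3/2}\varepsilon^\beta+kq\,\varepsilon^{(d-2)\beta}\big)=o(\bar q).$$
For $n\ge5$, the remaining terms in (16) have Hessian $O(\varepsilon^{s+1}\ell)=o(\bar q)$. ∎

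By Möbius invariance and Proposition 6(3), the point $y=0$ gives a nodal solution $V$ on $\mathbb R^n$. This also covers Theorem 1 when $M$ is conformal to the sphere.

## 5. Comparison of $M$ with the flat model

For $n\ge7$, put $\Omega=\gamma'\sum_{j\ \mathrm{small}}|W(x_j)|^2\mu_j^4$. For $n\le6$, put $\Omega=0$.

**Proposition 8.** *For $\mathfrak b\in\mathcal B$ and $\|y\|_\infty\le r_0/2$,*
$$F_M=F_0+[\Phi(\kappa)-I_*]-\Omega+\mathcal R,$$
*where the bracket occurs only in Setting I. We have $\Omega=\mathcal O(\varepsilon^{s+2\beta})$. The remainder $\mathcal R$ and its first two $y$-derivatives are $O(\varepsilon^{s+1/3})$. In Setting I with $n\ge5$,*
$$|\partial_\kappa(F_M-\Phi)|\lesssim\varepsilon^s.\tag{19}$$

*Proof.* We compare the terms of (13).

**Single blocks.** By (8), (9) and the definition of $\mathcal B$, the errors in (6) sum to $\mathcal O(\varepsilon^{s+1}\ell)$. The bound on $\Omega$ is immediate in Setting II. In Setting I, either $W=0$, or $s\le9$ and
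$$\Omega=\mathcal O\big(\varepsilon^8(|W(x_0)|+\varepsilon)^2\big).\tag{20}$$

**Pairs of small bubbles.** We have
$$\int_Mv_i^pv_j-\int_{\mathbb R^n}U_i^pU_j=\mathcal O(\varepsilon^2\chi_{ij}^{s/2}).$$
On $|\xi|\le C\varepsilon$, this follows from (7). On the complement, (7) and (8) bound the error by $C\mu_i^2(\mu_i\mu_j)^{s/2}\varepsilon^{-s}\lesssim\mu_i^2\chi_{ij}^{s/2}$.

For $n\ge4$, (5) gives $\int E_jv_i=\mathcal O(\int_Mv_iv_j)=\mathcal O(\varepsilon^2\ell\chi_{ij}^{s/2})$. For $n=3$, it gives $\mathcal O((\mu_i\mu_j)^{1/2})$. By (3) and (9), all these errors sum to $\mathcal O(\varepsilon^{s+1}\ell)$.

**Pairs involving $v^\kappa$.** In the chart, $v^\kappa-U_k=\mathcal O(\varepsilon+|\xi|)$. Thus $\int v_i^pv^\kappa$ differs from its flat counterpart by $\mathcal O(\varepsilon\mu_i^{s/2})$. By Lemma 3, $\int E^\kappa v_i$ is $\mathcal O(\varepsilon^{s/2}\mu_i^{s/2})$ along $y$-paths, and $\mathcal O(\mu_i^{s/2})$ along $\kappa$-paths. By (9), the total errors are $\mathcal O(\varepsilon^{s+1/2})$ and $\mathcal O(\varepsilon^s)$, respectively.

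**Corrections.** If $n\ge5$, both $\mathcal J_M$ and $\mathcal J_0$ are $O(\varepsilon^{s+1}\ell)$, together with two derivatives. If $n\le4$, Lemma 9 below gives $|\mathcal J_M-\mathcal J_0|\lesssim\varepsilon^{s+1/2}$. All higher derivatives along $y$-paths are bounded by Proposition 6(2). One-variable interpolation, with a sufficiently high derivative, bounds the first two derivatives by $C\varepsilon^{s+1/3}$. ∎

**Lemma 9.** *In Setting I with $n\in\{3,4\}$, we have $|\mathcal J_M-\mathcal J_0|\lesssim\varepsilon^{s+1/2}$ for $\|y\|_\infty\le r_0$.*

*Proof.* Let $(\phi,c)$ be the flat critical point.

**Step 1: a pointwise bound.** In the spherical picture, we claim that
$$\mathsf m:=\sup|\phi|+\max_{j\ge1}|c_j|/q\lesssim1.$$
The quantity is finite by elliptic regularity. Suppose $\mathsf m\to\infty$, and put $\psi=\phi/\mathsf m$. The equation $L\phi=N'(\phi)+\sum c_j\cdot Z_j$, with $B\lesssim1$ and $qU_j\lesssim1$, gives
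$$|L\psi|\lesssim\sum_{j\ge1}U_j^{p-1}+\frac{1+|\phi|^p}{\mathsf m}.$$
Splitting the Green integral at an optimal radius gives
$$\sup L^{-1}|\phi|^p\lesssim\|\phi\|_{p+1}^{p-1}\sup|\phi|=o(\mathsf m).$$
Up to a uniform $o(1)$, therefore, $\psi$ is the potential of a function bounded by $C\sum_{j\ge1}U_j^{p-1}$. Since $L^{-1}U_j^{p-1}\lesssim\tau/(\tau+r_j)$ and $\tau k\ell\to0$,
$$|\psi|\lesssim\frac{\tau}{\tau+r}+o(1).$$

We can thus choose $j$ such that either $|c_j|\ge\mathsf mq/2$, or $|\psi|\ge1/2$ somewhere within $O(\tau)$ of $\omega_j$. Rescale at that bubble. The potential representation gives a locally uniform subsequential limit $\psi_\infty$. The rescaled coefficient $\int_0^1f'(w+t\phi)\,dt$ converges to $pU^{p-1}$ in $L^{n/2}_{\rm loc}$. With $Z$ the constraint vector of $U$, we obtain
$$-\Delta\psi_\infty=pU^{p-1}\psi_\infty+\bar c\cdot Z,\qquad \int Z\psi_\infty=0,\qquad |\psi_\infty|\lesssim(1+|\xi|)^{-1},$$
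and $(\psi_\infty,\bar c)\ne0$. The right side of the equation is $O((1+|\xi|)^{-5})$, so $\psi_\infty\in\dot H^1$. Testing against the kernel gives $\bar c=0$. Nondegeneracy then gives $\psi_\infty=0$, a contradiction.

In conformally invariant form, we have proved
$$\bar B+\max_j|c_j|U_j\lesssim U_0,\qquad |L\phi|\lesssim U_0\sum_jU_j^{p-1}.\tag{21}$$

**Step 2: localization.** Return to $\mathbb R^n$, with the placement of Setting I. Put $\rho=\min(1,|\xi|)$ and
$$\mathcal D=|\nabla\phi|^2+\frac{\phi^2}{|\xi|^2}+A^{p-1}\bar B^2+\bar B^{p+1}+A\sum{}'U_j^p+\sum_j\big(|c_j|^2U_j^{p+1}+U_j^{p-1}\phi^2\big).$$
Then $\int\mathcal D\lesssim\lambda^2\lesssim\varepsilon^{s-1}$. We claim that
$$\int\rho\,\mathcal D\lesssim\varepsilon^{s+1/2}.\tag{22}$$
The region $|\xi|\le2\varepsilon^{3/2}$ satisfies this bound immediately. By (21) and Caccioppoli's inequality, the rest is at most a constant times
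$$\int_{|\xi|\ge\varepsilon^{3/2}}\rho\,U_0^2\Big(|\xi|^{-2}+\sum_jU_j^{p-1}\Big).$$
Since $U_0\lesssim\varepsilon^s|\xi|^{-s}$, the first term is $O(\varepsilon^2\ell)$ for $n=3$ and $O(\varepsilon^{5/2})$ for $n=4$. It dominates the $j=0$ term everywhere. By (8) and (9), it dominates the whole sum on $|\xi|\ge C\varepsilon$.

For each $j\ge1$, the spherical picture gives $\int U_0^2U_j^{p-1}\lesssim\varepsilon^{2s}\ell$. The remaining terms therefore contribute $O(\varepsilon k\varepsilon^{2s}\ell)$. This proves (22).

**Step 3: transplantation.** Let $\eta_0$ be a fixed cutoff in the chart, equal to 1 near the origin. On $M$, take
$$\mathbf p=\big(\eta_0\phi,(c_0,\dots,c_{k-1},0)\big).$$
In the chart, the metric and the ratios $v_j/U_j$ differ from their flat values by $O(\varepsilon^2+\rho)$. For $j<k$, the vectors $Z_j$ differ by $O((\varepsilon^2+\rho)U_j^p)$. By (5), (9) and (21), each of
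$$\sup\sum_{j<k}|E_j|,\qquad |c_k|,\qquad \int|\eta_0\phi|,\qquad \sup_{\text{outside the chart}}B$$
is $O(\varepsilon^s)$.

Compare the two Lagrangians term by term. For their differentials, compare the test function $\psi$ on $M$ with $\eta_0\psi$ on $\mathbb R^n$. To estimate the changes in $N$ and $N'$, apply the argument for (14) along the segment from $(U_j)$ to $(v_j)$. Hölder's inequality and Lemma 5 give
$$|\mathcal L_M(\mathbf p)-\mathcal J_0|+\|D\mathcal L_M(\mathbf p)\|^2
\lesssim\int(\varepsilon^2+\rho)\mathcal D+\varepsilon^{2s}\lesssim\varepsilon^{s+1/2}.$$
Proposition 6(1) completes the proof. ∎

## 6. Proof of Theorem 1

By Propositions 7 and 8, the Hessian of $F_M(\mathfrak b,\cdot)$ on $\{y\in Y:|y|\le\varepsilon^\beta\}$ equals $D^2F_0(0)|_Y+o(\bar q)$. Its gradient at zero is $O(\varepsilon^{s+2\beta})=o(\bar q\varepsilon^\beta)$. The contraction principle gives a unique critical point $y(\mathfrak b)$ in this ball.

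The function $\mathcal F(\mathfrak b)=F_M(\mathfrak b,y(\mathfrak b))$ is $C^2$, and
$$\mathcal F(\mathfrak b)=F_M(\mathfrak b,0)+O\big(|\nabla_yF_M(\mathfrak b,0)|^2/\bar q\big).\tag{23}$$
In particular, uniformly on $\mathcal B$,
$$\mathcal F=F_0(0)+[\Phi-I_*]-\Omega|_{y=0}+o(\varepsilon^{s+2\beta}).\tag{24}$$

By the submersion property in §2.4 and Proposition 6(3), every interior critical point of $\mathcal F$ gives a nodal solution $u_k$. It satisfies $\int|u_k|^{p+1}=n\mathcal F=kS^{n/2}+O(1)$. It remains to find such a critical point.

### 6.1 Dimensions at most 9, and locally conformally flat metrics

Use Setting I. Here $\mathcal B=\mathcal P\times\{\Phi\le\Phi_0+\varepsilon^s\}$ is compact, and $\mathcal F=\Phi+\text{constant}+o(\varepsilon^s)$. Its minimum is therefore interior.

### 6.2 Dimensions 10 and 11, when $W$ has a zero

Again use Setting I. Let $e_*$ be a frame at a zero of $W$. Since $\Phi$ is analytic, the Łojasiewicz inequality gives $\nu>0$ such that
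$$|\nabla\Phi|\gtrsim(\Phi-\Phi_0)^{1-\nu}$$
near its compact set of minima. Choose $\beta$ with $(s+3\beta)(1-\nu)<s$, and put
$$O'=\{\Phi\le\Phi_0+\varepsilon^{s+3\beta}\},\qquad 
\mathcal P'=\{e:\varepsilon^8|W(x_0)|^2\le\varepsilon^{s+2\beta}\}.$$
By (19), the field $-\nabla\mathcal F$ points into $O'$ along $\mathcal P'\times\partial O'$.

Set $\tilde{\mathcal F}=\varepsilon^{-s-2\beta}(\mathcal F-F_0(0)-\Phi_0+I_*)$. By (20) and (24), $\tilde{\mathcal F}=o(1)$ on $\{e_*\}\times O'$. The $j=0$ term gives $\Omega\gtrsim\varepsilon^8|W(x_0)|^2$. Hence, for a fixed $\eta>0$, we have $\tilde{\mathcal F}\le-3\eta$ on $\partial\mathcal P'\times O'$.

Suppose $\mathcal P'\times O'$ contains no critical point with $\tilde{\mathcal F}\ge-\eta$. Take the negative gradient flow, cut off where $\tilde{\mathcal F}\le-2\eta$. It preserves $\mathcal P'\times O'$, fixes $\partial\mathcal P'\times O'$, and moves the whole set into $\{\tilde{\mathcal F}\le-\eta\}$ in finite time.

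Apply this deformation to a slice $\mathcal P'\times\{\kappa\}$, project to $\mathcal P$, and extend by the identity. We obtain a self-map of the closed manifold $\mathcal P$ that is homotopic to the identity and omits $e_*$. This contradicts invariance of the degree modulo 2.

### 6.3 Dimensions at least 10, when $W$ has no zeros

Use Setting II. By an initial conformal change, assume that $\operatorname{Ric}_g(x_*)=0$ at some point $x_*$. On the boundary $\sum\mu_j^4=\varepsilon^{s+2\beta}$, formula (24) gives $\mathcal F<F_0(0)$. We will show that:

- $\mathcal F\to F_0(0)$ uniformly as $\delta\to0$;
- $\mathcal F>F_0(0)$ somewhere.

Since $(e,R)$ ranges over a compact set, $\mathcal F$ then has an interior maximum.

From now on **$k$ is fixed**, and constants may depend on it. Let $V^R$ be the flat solution with parameters $R$, $y=0$ and $\delta=1$. Its Kelvin transform is $C^2$, so $|\nabla^dV^R|\lesssim(1+|\xi|)^{-s-d}$ for $d\le2$. In the chart, put
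$$\tilde V=\eta_0\,\delta^{-s/2}V^R(\cdot/\delta).$$
Since $g$ is Euclidean up to $O(|\xi|^2)$ and $n\ge10$,
$$\|I'(\tilde V)\|=O(\delta^2),\qquad I(\tilde V)=F_0(0)+O(\delta^2).$$

By (7) and the formula preceding it, $\tilde V-w$ is within $O(\delta^2)$ in $H^1$ of the transplanted flat correction. It also satisfies the constraints up to $O(\delta^2)$. Proposition 6(1), applied to $(\tilde V-w,0)$, gives
$$c=O(\delta^2),\qquad F_M(\mathfrak b,0)=I(\tilde V)+O(\delta^4).$$
By (15), $\nabla_yF_M(\mathfrak b,0)=O(\delta^2)$. Hence (23) gives $\mathcal F=I(\tilde V)+O(\delta^4)$, proving the first assertion.

For a frame at $x_*$, the normal-coordinate expansion of the metric gives
$$\mathcal F=F_0(0)\pm\frac{\delta^2}{6}\,\mathcal W(V^R)+O(\delta^3),\qquad 
\mathcal W(V):=\int_{\mathbb R^n}H_{ij}\,\partial_iV\,\partial_jV.$$
Here $H_{ij}(\xi)=W_{iajb}(x_*)\xi^a\xi^b$, and the sign depends only on the curvature convention. The next lemma proves the second assertion.

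**Lemma 10.** *The function $R\mapsto\mathcal W(V^R)$ takes both signs.*

*Proof.* Define
$$\mathsf T=n\,dV\otimes dV-sV\nabla^2V-\Big(|\nabla V|^2-\frac snV\Delta V\Big)\mathrm{Id}.$$
This tensor is trace-free and is $O(|\xi|^{2-2n})$ at infinity. The equation for $V$ shows that it is divergence-free.

Where $V\ne0$, it is a nonzero multiple of the trace-free Hessian of $|V|^{-2/s}$. If $\mathsf T$ vanished identically, $|V|^{-2/s}$ would be a polynomial on each nodal domain. This is impossible near a finite boundary point of such a domain. Thus $\mathsf T\not\equiv0$.

The tensor $H$ is also trace-free and divergence-free. Integration by parts gives
$$(2n-2)\,\mathcal W(V)=\int\langle H,\mathsf T\rangle.$$
Since $\mathsf T$ is symmetric and divergence-free, its moments of orders zero and one vanish. Hence translations of $V$ preserve $\mathcal W$, and dilations preserve its sign. Every Möbius image of $V$ is a translate and dilate of some $V^R$. Moreover, the average of $\mathcal W$ over Euclidean rotations is zero. It therefore suffices to find one Möbius image with $\mathcal W\ne0$.

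Suppose there is none. The tensor $\mathsf T$ is a constant multiple of $V^2$ times the trace-free Ricci tensor of $|V|^{4/s}|d\xi|^2$. Under the Kelvin transform, it thus becomes $|\xi|^{-2s}\iota^*\mathsf T$, where $\iota(\xi)=\xi/|\xi|^2$. Since $H(\xi)\xi=0$, the pairing becomes $\int|\xi|^{-4}\langle H,\mathsf T\rangle$. Applying this to every translate of $V$ gives
$$\sum_{i,j}\mathsf T_{ij}*\big(|\xi|^{-4}H_{ij}\big)=0.$$
The same holds with $W(x_*)$ replaced by any orthogonal transform of it.

Each $H_{ij}$ is a harmonic quadratic polynomial. The Fourier transform of $|\xi|^{-4}H_{ij}(\xi)$ is therefore a fixed nonzero multiple of $|\eta|^{-n}H_{ij}(\eta)$ [St, Chapter III, §3]. Hence
$$\langle H(\eta),\widehat{\mathsf T}(\eta)\rangle=0\qquad(\eta\ne0)$$
for all these transforms of $W(x_*)$.

For fixed $\eta$, the resulting tensors $H(\eta)$ span an $O(n-1)$-invariant space of trace-free symmetric tensors on $\eta^\perp$. This space is nonzero because $W(x_*)\ne0$. By irreducibility it contains all such tensors. The real and imaginary parts of $\widehat{\mathsf T}(\eta)$ are of this type, so $\widehat{\mathsf T}=0$, a contradiction. ∎

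This completes the proof of Theorem 1. ∎
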